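\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bQ}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\br}{\overline{\rho}}
\newcommand{\e}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ho}{\widehat{\otimes}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}
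\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\sss}{\mathrm{ss}}

\title[Automorphy of quintic Dwork threefolds]
{Automorphy of the quintic Dwork threefolds over totally real fields and
reciprocity of quintic trinomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field. We prove that the whole middle cohomology, of rank $204$, of every smooth threefold
$$X_0^5+X_1^5+X_2^5+X_3^5+\phi X_4^5-5\psi X_0X_1X_2X_3X_4=0,\qquad \psi,\phi\in F,$$
is automorphic over $F$. There is no irreducibility hypothesis and no condition at any place. In particular the mod $2$ representation of the mirror is automorphic over $F$ itself. This removes the quadratic extension, the sign condition and the parity condition from a theorem of Tsuzuki and Yamauchi. The proof works at the prime $5$, where the residual image is as small as possible. It rests on a case of the Fontaine--Mazur conjecture for residually scalar representations of any rank, which allows semistable non-ordinary behaviour at $p$. We also determine the mod $2$ monodromy of the Dwork family in every odd degree, as conjectured by Yamauchi.
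\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For each prime $p$ fix an isomorphism $\bQ_p\simeq\C$. An $n$-dimensional $p$-adic representation of the Galois group $G_K$ of a number field is called \emph{automorphic} if, at almost all places, its Frobenius eigenvalues are the Satake parameters of $\Pi\otimes|\det|^{(1-n)/2}$ for an isobaric automorphic representation $\Pi$ of $\GL_n(\A_K)$. The cohomology of a smooth projective variety is expected to be automorphic over its field of definition. To prove this one looks for a prime at which the residual image is small. A smaller image makes residual automorphy easier, but it makes the lifting to characteristic zero harder.

We consider the twisted quintic Dwork family
\begin{equation}\label{X}
X=X_{\psi,\phi}:\ X_0^5+X_1^5+X_2^5+X_3^5+\phi X_4^5-5\psi X_0X_1X_2X_3X_4=0,
\end{equation}
where $\psi,\phi\in K$ and $\phi(\psi^5-\phi)\ne0$, so that $X$ is smooth. The usual family is the case $\phi=1$. The group
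$\Gamma=\{(\zeta_i)\in\mu_5^5\mid\prod\zeta_i=1\}/\mu_5$ acts on $X_{\bQ}$. The space
$$V_\ell=H^3_{\rm et}(X_{\bQ},\bQ_\ell)^\Gamma$$
is the middle cohomology of the mirror of $X$. It has rank $4$ and Hodge--Tate weights $0,1,2,3$. It is symplectic with multiplier $\e^{-3}$, where $\e$ is the cyclotomic character, of Hodge--Tate weight $-1$. Let
$$\br_{\psi,\phi,2}:G_K\lra\GSp_4(\F_2)$$
be the reduction of $H^3_{\rm et}(X_{\bQ},\Z_2)^\Gamma$, and put $f_{\psi,\phi}(x)=4x^5-5\psi x^4+\phi$.

Tsuzuki and Yamauchi \cite{TY} identified the image of $\br_{\psi,\phi,2}$ with the Galois group of $f_{\psi,\phi}$ when this polynomial is irreducible. Our first result removes that hypothesis and proves \cite[Conjecture 1.2]{Ya}.

\begin{thm}\label{image}$($Section \ref{mod2}$)$
\begin{enumerate}
\item The representation $\br_{\psi,\phi,2}$ is the sum-zero part of the permutation representation over $\F_2$ on the roots of $f_{\psi,\phi}$.
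\item Let $N\ge5$ be odd. The geometric monodromy group modulo $2$ of the rank $N-1$ invariant part of the Dwork family of degree $N$ is $S_N$ if $N-1$ is a power of $2$, and $S_{N+1}$ if $N+1$ is a power of $2$. Otherwise it is ${\rm O}^+_{N-1}(\F_2)$ for $N\equiv\pm1$ and ${\rm O}^-_{N-1}(\F_2)$ for $N\equiv\pm3\pmod 8$.
\end{enumerate}
\end{thm}

Now let $K=F$ be totally real. The main theorem of \cite{TY} attaches a Hilbert--Siegel cusp form of parallel weight three to $\br_{\psi,\phi,2}|_{G_M}$. It assumes that the Galois group of $f_{\psi,\phi}$ is $F_{20}$, $A_5$ or $S_5$, that all complex conjugations have type $(2,2)$, and that $[F:\Q]$ is even in the case $A_5$. In the generic case $S_5$ the field $M$ is a quadratic extension of $F$.

Using the $2$-adic lifting theorem of Boxer, Calegari, Gee and Pilloni \cite{BCGP}, Yamauchi \cite{Ya} later proved the automorphy of $V_\ell$ for many fibres. For $F=\Q$ and $\phi=1$ he assumes that $\psi<1$, that $f_{\psi,1}$ is irreducible, and a condition on $\psi$ at $2$. Under further conditions he shows that $L(s,H^3(X))$ is entire. For arbitrary fibres one has potential automorphy and meromorphic continuation (\cite{HSBT}, \cite{BL}, \cite{PT}). Our main theorem treats every fibre and the whole cohomology.

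\begin{thm}\label{main}$($Section \ref{quintic}$)$
Let $F$ be a totally real field, and let $\psi,\phi\in F$ satisfy $\phi(\psi^5-\phi)\neq0$. Then $V_\ell$ and $H^3_{\rm et}(X_{\bQ},\bQ_\ell)$ are automorphic over $F$. With the Euler factors at bad places supplied by the automorphic representation, $L(s,H^3(X))$ is entire and satisfies the expected functional equation.
\end{thm}

\begin{cor}\label{siegel}
Let $\Pi$ be the automorphic representation of $\GL_4(\A_F)$ attached to $V_\ell$.
\begin{enumerate}
\item For almost all $v$, the Hecke polynomial of $\Pi_v$ is congruent modulo $2$ to
$(1-T)^{-1}\prod_i(1-T^{d_i})$, where the $d_i$ are the degrees of the irreducible factors of $f_{\psi,\phi}$ modulo $v$.
\item Suppose that $\Pi$ is cuspidal. This holds if the Galois group of $f_{\psi,\phi}$ is $F_{20}$, $A_5$ or $S_5$. Then there is a holomorphic Hilbert--Siegel Hecke eigen cusp form $h$ over $F$ of parallel weight three, unramified wherever $X$ has good reduction, with $\rho_{h,\ell}\simeq V_\ell^{\sss}$ for all $\ell$. In particular $\br_{h,2}^{\,\sss}\simeq\br_{\psi,\phi,2}^{\,\sss}$.
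\end{enumerate}
\end{cor}

We do not lift from the prime $2$. We use the prime $5$, at which $G_{F(\zeta_5)}$ acts on $H^3$ through a pro-$5$ group, and we prove a general theorem for such representations. A representation is \emph{strongly irreducible} if it is irreducible on every open subgroup. For a CM field $E$, we call $\rho:G_E\to\GL_n(\bQ_p)$ \emph{polarized} if there are a totally odd character $\mu$ of $G_{E^+}$ and a perfect symmetric pairing with
$\langle\rho(g)x,\rho(cgc)y\rangle=\mu(g)\langle x,y\rangle$ for $g\in G_E$. Here $c$ is a complex conjugation.

\begin{thm}\label{FM}$($Section \ref{scalar}$)$
Let $n\ge2$ and $p\nmid2n$. Let $K$ be totally real or CM, and let $\rho:G_K\to\GL_n(\bQ_p)$ be strongly irreducible and unramified almost everywhere. Assume the following.
\begin{enumerate}
\item If $K$ is totally real, $\rho$ is symplectic with totally odd multiplier. If $K$ is CM, $\rho$ is polarized, and either $n=2$ or $\zeta_p\notin K$.
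\item At each $v\mid p$, $\rho$ is de Rham with distinct Hodge--Tate weights. Moreover, either it is potentially crystalline at $v$, or its weights at each embedding of $K_v$ form an arithmetic progression.
\item $\br^{\,\sss}$ becomes scalar over a solvable CM extension of $K$.
\end{enumerate}
Then $\rho$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_n(\A_K)$.
\end{thm}

Residually reducible representations of rank two were treated by Skinner--Wiles \cite{SW} and Pan \cite{Pan}, and, in the ordinary case over general totally real fields, by Dotto--Thorne \cite{DT}. In higher rank, the theorem of Allen--Newton--Thorne \cite{ANT} needs ordinarity and a Steinberg place. A fibre of (\ref{X}) need not have either property.

The proof of Theorem \ref{FM} has three parts. First, on the Fargues--Fontaine curve, we show that semistable representations with the same $(\varphi,N)$-module and weights lie, after a finite extension, on one component of a lifting ring. This is an arithmetic counterpart of the connectedness of period domains proved by Gleason--Louren\c co \cite{GL}.

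Second, we join two global representations by a family which is ramified at Taylor--Wiles places, and we carry an eigenform along this family. The room given by such places is also exploited in \cite{DT}. Our construction of the family is in the spirit of the relative deformation theory of Fakhruddin--Khare--Patrikis \cite{FKP}, and the use of approximations modulo $p^N$ goes back to Khare \cite{Kh}. The treatment of residually trivial Taylor--Wiles places follows Pan \cite{Pan} and Newton--Thorne \cite{NT}. The vanishing theorem of \cite{NT} is an essential input.

Third, we produce an automorphic starting point by the Khare--Wintenberger method and Harris's tensor product trick, both as used in \cite{BLGGT}.

\begin{rmk}
As in \cite{TY}, the passage to a holomorphic form in Corollary \ref{siegel}(2) uses \cite{GT}, and so depends on Arthur's classification. We prove no automorphy for parameters which are not totally real, and we do not lower the level of $h$ to the conductor of $\br_{\psi,\phi,2}$.
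\end{rmk}

Section \ref{mod2} proves Theorem \ref{image}. Sections \ref{local}, \ref{lifting} and \ref{scalar} contain the three parts just described, and Section \ref{quintic} returns to the threefolds. A reader who accepts Theorem \ref{FM} can go from Section \ref{mod2} directly to Section \ref{quintic}.

Throughout, $L/\Q_p$ is a finite extension with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $L$ freely, so that the points we use are rational and the components we use are geometrically irreducible. For irreducible polarized representations, automorphy is unaffected by algebraic twists. It ascends and descends along solvable CM extensions which preserve irreducibility, and it passes from a cyclic induction to the inducing representation (\cite[Lemmas 2.2.1, 2.2.2, 2.2.4]{BLGGT}). We use these facts and cyclic automorphic induction \cite{AC} without comment.

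\section{mod 2 Galois representations}\label{mod2}

\begin{lem}\label{levelt}
Let $A,B\in\GL_n(k)$, for a field $k$, satisfy ${\rm rank}(A-B)\le1$.
\begin{enumerate}
\item If their characteristic polynomials are coprime, then $\langle A,B\rangle$ is absolutely irreducible, and these polynomials determine $(A,B)$ up to conjugacy.
\item If $A$ and $B$ are unipotent, then $\langle A,B\rangle$ is unipotent.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is Levelt's theorem. The proof in \cite[Section 3]{BH} works over any field. For (2) we may assume that the group is irreducible. Take a vector $v\neq0$ fixed by $A$ and a linear form $\lambda\ne0$ fixed by $B$. Then $\lambda(A-B)v=0$. By the rank condition, $(A-B)v=0$ or $\lambda(A-B)=0$. So the group fixes $v$ or $\lambda$, and it is trivial.
\end{proof}

Let $N$ be odd, and consider the analogue of (\ref{X}) in degree $N$. Where $\psi\ne0$, rescaling the last coordinate shows that the family is pulled back from the line with coordinate $t=\psi^N/\phi$. By \cite[Section 1]{HSBT}, the monodromy of the invariant part over $\mathbb P^1\setminus\{0,1,\infty\}$ is generated by matrices $A,B$ with characteristic polynomials $(x^N-1)/(x-1)$ and $(x-1)^{N-1}$, and $T=A^{-1}B$ is a symplectic transvection.

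Let $G$ be the group generated by $A$ and $B$ modulo $2$. It is absolutely irreducible by Lemma \ref{levelt}. Since $A$ has odd order and $B$ has $2$-power order, the conjugates of $T$ generate $G$. Hence $G$ is also the mod $2$ monodromy group over the $\psi$-line.

\begin{proof}[Proof of Theorem \ref{image}]
(1) Both representations are fibres of lisse $\F_2$-sheaves on the space of pairs $(\psi,\phi)$ over $\Q$. With $x=\psi y$, the equation $f_{\psi,\phi}=0$ reads $y^4(5-4y)=t^{-1}$. Its local monodromies at $t=0,\infty,1$ are a $5$-cycle, a $4$-cycle and a transposition. By Lemma \ref{levelt}(1), the space of geometric homomorphisms between the two sheaves is a line over $\F_2$. Its nonzero element is necessarily $G_\Q$-invariant, so the sheaves are isomorphic.

(2) The quadratic forms refining the alternating pairing form an affine space under the dual of the representation. As $1$ is not an eigenvalue of $A$, exactly one of them, say $q$, is $A$-invariant. Write $Tx=x+\langle x,v\rangle v$, and let $w\neq0$ be fixed by $B$. Then $Tw=A^{-1}w\ne w$, so $\langle w,v\rangle=1$ and $q(w+v)=q(w)$. This gives $q(v)=1$, so $T$ preserves $q$.

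The $A$-module is semisimple and multiplicity free. It is therefore an orthogonal sum of hyperbolic pieces and of irreducible pieces, and the latter have minus type. So the type of $q$ depends only on the characteristic polynomial of $A$. We compute it on the even weight vectors of $\F_2^N$, with the cyclic shift and $q={\rm wt}/2$. There $\sum(-1)^{q}={\rm Re}\,(1+i)^N$, which is positive exactly when $N\equiv\pm1\pmod8$.

By McLaughlin \cite{Mc}, an irreducible subgroup of ${\rm O}(q)$ generated by transvections is ${\rm O}(q)$, or is $S_N$ or $S_{N+1}$ in its natural representation, with transpositions as transvections. In the last two cases $A$ is an $N$-cycle, by its characteristic polynomial. If $G=S_N$, then $B=AT$ has two cycles. Their lengths are powers of $2$ with odd sum $N$, so $N-1$ is a power of $2$. If $G=S_{N+1}$, then $T$ moves the fixed point of $A$. So $B$ is an $(N+1)$-cycle, and $N+1$ is a power of $2$. Conversely, for such $N$ these permutations have the required characteristic polynomials, and Lemma \ref{levelt}(1) identifies them with $(A,B)$.
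\end{proof}

\section{Local lifting rings}\label{local}
In this section $K/\Q_\ell$ is finite. If $\ell\ne p$, \emph{semistable} means that inertia acts unipotently.

\subsection{An equivalence relation}
Let $R_K$ be the reduced $\cO$-flat quotient of the lifting ring of the trivial representation $G_K\to\GL_d(\F)$ whose points are the semistable lifts. If $\ell=p$ we also fix the labelled Hodge--Tate weights.

Let $\mathcal W$ be the variety of pairs $(\Phi,N)\in\GL_d\times M_d$ with $N\Phi=q\Phi N$, where $q$ is the order of the residue field of $K$. The locus where $N$ has a given Jordan type is smooth and irreducible of dimension $d^2$, and $\Phi$ is generically semisimple on it. The closures of these loci are the components of $\mathcal W$. Up to formal variables, the complete local ring of $R_K[1/p]$ at a closed point is that of $\mathcal W$ at the associated Weil--Deligne representation (\cite[Section 3]{Ki}, \cite{BG}).

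It follows that each closed point $y$ lies on exactly one component whose generic Jordan type is that of $y$. We call it the \emph{own component} of $y$. The locus of a given Jordan type is thus partitioned by its intersections with the components of that type. Hence:
\begin{itemize}
\item[$(*)$] In a connected family of points of $R_K[1/p]$ with constant Jordan type, the own component is constant.
\end{itemize}
A point coming from a regular algebraic polarized cuspidal representation is smooth, by local-global compatibility \cite{Ca} and genericity \cite{Al}. It therefore lies on no component other than its own.

For potentially semistable $V$ and $V'$, write $V\approx V'$ if, for some finite extension $K'/K$ and some bases, they define points of $R_{K'}$ with the same own component.

\begin{lem}\label{equiv}
\begin{enumerate}
\item Suppose that a representation of $G_K$ over a geometrically connected reduced affinoid has semistable fibres, with constant Jordan type and weights. Then any two fibres are related by $\approx$.
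\item If $V\approx V'$, the defining property holds for any bases and all large $K'$. The relation $\approx$ is an equivalence relation, compatible with sums and tensor products. Unramified characters are equivalent to $1$.
\item Every $V$ is equivalent to a representation with $\Phi$ semisimple. If $\ell\ne p$, the class of $V$ depends only on its Jordan type.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), restrict to an open subgroup on which the matrices are power-bounded and congruent to $1$ modulo $p$, and apply $(*)$.

For (2), apply $(*)$ to the locus of generic Jordan type in a component, or in a product of two components. This treats restriction, sums and tensor products. Then apply (1) to the conjugates of $V$ over a connected affinoid in $\GL_d$, and to the unramified character with value $1+ps$, $|s|\le1$.

For (3), the points with $\Phi$ semisimple are dense in each component. If $\ell\neq p$, such a point is a sum of unramified twists of the standard special representations.
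\end{proof}

\subsection{Changing the filtration}
From now on $\ell=p$.

\begin{thm}\label{fil}
If $V$ and $V'$ are semistable, with isomorphic $(\varphi,N)$-modules and the same labelled Hodge--Tate weights, then $V\approx V'$.
\end{thm}

Let $C$ be the completion of $\overline K$, and let $\cX$ be the Fargues--Fontaine curve attached to $C^\flat$ and $L$ \cite{FF}. For each $\tau:L\to C$ it has a point $\infty_\tau$, with complete local ring $B^+=B^+_{\rm dR}$ and uniformizer $t$. Vector bundles on $\cX$ are sums of stable bundles and are classified by their slopes. We have $H^0(\cO_\cX)=L$ and $H^1(\cO_\cX)=0$, and a bundle with non-negative slopes is generically generated by its sections. Spaces of sections are $L$-Banach spaces. Exact sequences of such spaces split, so they stay exact after $\ho_LA$ for an affinoid algebra $A$.

A \emph{disc with holes} is an affinoid subdomain ${\rm Sp}\,A$ of the disc $|s|\le1$ over $L$ which contains $0$ and $1$ and is geometrically the complement of finitely many open discs. We use the following remark several times.
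\begin{itemize}
\item[$(**)$] Given finitely many elements $s_j\ne0,1$ of residue fields $C_j$ of $\cX$, there is a disc with holes such that each $s-s_j$ is a unit of $C_j\ho A$.
\end{itemize}
Indeed, $C_j$ is an untilt of $C^\flat$, so it has the same residue field and value group as $\overline L$. Hence there is $a\in\overline L$ with $|s_j-a|<\min(|s_j|,|s_j-1|)$. Remove the open discs of radius $\min(|s_j|,|s_j-1|)$ about the conjugates of $a$.

Let $\cE$ be a bundle of rank $d$. Let $\mathbf h$ be a collection of integers $0\le h_{\tau,1}\le\dots\le h_{\tau,d}$ with total sum $\deg\cE$. Let $\cM(\cE,\mathbf h)\subset H^0(\cE)^d$ be the set of maps $g:\cO_\cX^d\to\cE$ with elementary divisors $t^{h_{\tau,i}}$ at each $\infty_\tau$. By degree, such a map is an isomorphism elsewhere.

For a disc with holes put $B^+_A=\varprojlim_h(B^+/t^h)\ho_{\tau}A$. A \emph{family} is a pair $(g,b)$ with the following property: $g\in H^0(\cE)^d\ho A$, each $b_\tau=(b_{\tau,i})_i$ is a basis of $\widehat\cE_{\infty_\tau}\otimes B_A^+$, and the image of $g$ at $\infty_\tau$ is $\bigoplus_it^{h_{\tau,i}}B^+_Ab_{\tau,i}$. Its \emph{ends} are $g(0)$ and $g(1)$.

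\begin{lem}\label{open}
Let $(g,b)$ be a family, or a single point with an adapted basis $($and $A=L)$. For $b'$ close to $b$, let
$$T_{b'}:H^0(\cE)\ho A\lra\bigoplus_{\tau,i}B^+_A/t^{h_{\tau,i}}$$
be given by the coordinates in $b'$. Then $T_{b'}$ is split surjective, its kernel has a basis $g'$ close to $g$, and $(g',b')$ is a family.
\end{lem}
\begin{proof}
First take $b'=b$. Let $h\ge h_{\tau,i}$ for all $\tau,i$, and put $\infty=\sum\infty_\tau$. The polar part map $H^0(\cO_\cX(h\infty))\to\bigoplus_\tau t^{-h}B^+/B^+$ is split surjective. So, given local sections $z=(z_\tau)$, we can choose $w\in H^0(\cO_\cX(h\infty))^d\ho A$, continuously and $A$-linearly in $z$, with the polar parts of $g^{-1}z$. Then $gw$ has no poles and is congruent to $z$ modulo the image of $g$. This gives a section of $T_b$.

The determinant of any $d$ elements of $\ker T_b$ lies in
$H^0\big(\det\cE(-\sum h_{\tau,i}\infty_\tau)\big)\ho A\simeq A$, and $\det g$ is a unit of $A$. By Cramer's rule, $\ker T_b=gA^d$.

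A small perturbation of a split surjection is split surjective, and its kernel is the image of the old kernel under a map close to the identity. This gives $g'$. Its determinant is again a unit, so $(g',b')$ is a family.
\end{proof}

\begin{prop}\label{conn}
Let $f$ be a locally constant function on $\cM(\cE,\mathbf h)$ which takes equal values at the two ends of every family. Then $f$ is constant.
\end{prop}
\begin{proof}
The families $g\cdot((1-s)+sa)$, which exist by $(**)$, show that $f(ga)=f(g)$ for $a\in\GL_d(L)$. This settles $d=1$, and we argue by induction on $d$. After twisting $\cE$ we may assume that all $h_{\tau,1}=0$. We may also assume that $\cM(\cE,\mathbf h)$ is not empty. Then the slopes $\lambda_1\le\dots\le\lambda_d$ of $\cE$ are non-negative. Let $\mathbf h'$ be obtained by omitting the $h_{\tau,1}$.

\emph{Step 1: $f$ depends only on the first column.} Let $g\in\cM(\cE,\mathbf h)$. After a change of basis of $L^d$, its first column $v$ vanishes nowhere. Put $\cQ=\cE/\cO_\cX v$, with projection $\pi$. The points with first column $v$ are the $(v,g')$ with $\pi g'\in\cM(\cQ,\mathbf h')$. The map $H^0(\cE)\to H^0(\cQ)$ has kernel $Lv$ and a continuous linear section, and this section lifts families to families. By induction $f$ is constant on the points with first column $v$. Call the value $f(v)$.

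Choose adapted bases with $b_{\tau,1}=v$. Replace $b_{\tau,1}$ by a section $v'$ close to $v$, and apply Lemma \ref{open}. We find that $v'$ is the first column of a point close to $g$. Hence $f(v')=f(v)$.

\emph{Step 2: the generic quotient.} We use \cite[Theorem II.2.19]{FS}. Harder--Narasimhan polygons are upper semicontinuous in families, and a family with constant polygon is pro-\'etale locally constant. In particular it is constant if the base is the product of ${\rm Spa}\,C^\flat$ with a profinite set. After a small change of $v$, we may therefore assume that the polygon of $\cE/\cO_\cX v'$ is constant for $v'$ near $v$. We claim that the isomorphism class of $\cQ$ then depends only on $\cE$.

Let $w\in H^0(\cE)$. The quotients of $\cE$ by $v+sw$, for $s$ in a small ball of $\Z_p$, form a constant family. So there are maps $\pi_s:\cE\to\cQ$, continuous in $s$, with $\pi_0=\pi$ and $\pi_s(v+sw)=0$. Thus $\pi(w)=-\lim_{s\to0}s^{-1}\pi_s(v)$, and evaluation at $v$,
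$$\Hom(\cE,\cQ)\lra H^0(\cQ),$$
has dense image. It comes from a morphism of Banach--Colmez spaces, so its image is closed \cite{Co2}, and it is surjective. For a stable summand $\mathcal S$ of $\cQ$, of slope $\lambda$, we obtain an exact sequence
$$0\lra\Hom(\cQ,\mathcal S)\lra\Hom(\cE,\mathcal S)\lra H^0(\mathcal S)\lra0 .$$
The dimension and height of Banach--Colmez spaces are additive. For $H^0$ of a bundle they measure the degree and the rank of its part of slope $\ge0$. It follows that
$${\rm rk}\,\cE^{\le\lambda}={\rm rk}\,\cQ^{\le\lambda}+1,\qquad \deg\cE^{\le\lambda}=\deg\cQ^{\le\lambda}$$
for every slope $\lambda$ of $\cQ$.

From now on let $\lambda$ be the least slope of $\cQ$. The two equations give $\lambda\ge\lambda_2$ and $\sum_i\max(\lambda-\lambda_i,0)-\lambda=0$. The left side is strictly increasing for $\lambda\ge\lambda_2$, so $\lambda$ is determined by $\cE$. Subtracting the equations for successive slopes gives $\cQ^{>\lambda}\simeq\cE^{>\lambda}$. This proves the claim.

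\emph{Step 3: a pencil.} It remains to compare two such sections, with projections $\pi_0,\pi_1:\cE\to\cQ$. Fix $\det\cE\simeq\det\cQ$. The maximal minors of a map $\pi':\cE\to\cQ$ form a section $v(\pi')$ of $\cE$, which generates the kernel wherever $\pi'$ is surjective. By Step 1 we may perturb $\pi_0$ and $\pi_1$.

After a perturbation both maps induce isomorphisms $\cE^{>\lambda}\to\cQ^{>\lambda}$. Composing $\pi_1$ with an automorphism of $\cQ$, we make these isomorphisms equal. Then $\pi_s=(1-s)\pi_0+s\pi_1$ is surjective exactly where the induced map $\cE^{\le\lambda}\to\cQ^{\le\lambda}$ is.

The bundle of maps $\cE^{\le\lambda}\to\cQ^{\le\lambda}$ has non-negative slopes, so its sections span its generic fibre. That fibre is a space of $(r-1)\times r$ matrices, in which the non-surjective ones have codimension two. The lines through $\pi_0$ which meet them lie in a proper subvariety. After one more perturbation of $\pi_1$, the pencil therefore avoids them over the algebraic closure of the function field of $\cX$. So $\pi_s$ fails to be surjective at only finitely many closed points $(x_j,s_j)$ of $\cX\times\A^1$, and $s_j\neq0,1$. Choose $A$ by $(**)$.

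Cover the adic curve by two affinoids. If $B$ is the ring of one of them, the coordinates of $v(\pi_s)$ generate an ideal of $B\ho A$ which contains a nonzero element of the principal ideal domain $B$. Modulo each prime factor of that element it is the unit ideal. So it is the unit ideal, and
$$0\lra\cO_\cX\ho A\xrightarrow{v(\pi_s)}\cE\ho A\xrightarrow{\ \pi_s\ }\cQ\ho A\lra0$$
is split exact on both affinoids. Since $H^1(\cO_\cX)=0$, the \v Cech complex shows that $\pi_s$ is surjective on global sections. Lift a point of $\cM(\cQ,\mathbf h')$ through $\pi_s$, and add $v(\pi_s)$ as first column. This is a family, so $f(v(\pi_0))=f(v(\pi_1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fil}]
Fix $L$, and enlarge $K$ so that it contains every $\tau(L)$. After a Tate twist the weights are $-h_{\tau,i}\le0$. The common $(\varphi,N)$-module $D$ defines a $G_K$-equivariant bundle $\cE$ with $\widehat\cE_{\infty_\tau}=D_{K,\tau}\otimes_KB^+$. A filtration defines a modification of $\cE$ at the $\infty_\tau$. The filtration is admissible exactly when the modification is trivial, and the sections of the modification then form the associated semistable representation \cite[Chapter 10]{FF}. Call a basis $b$ \emph{algebraic} if it lies in $\bigoplus_\tau D_{K,\tau}\otimes\overline K$. Thus $V$ and $V'$ give points of $\cM(\cE,\mathbf h)$ with algebraic adapted bases.

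Let $(g,b)$ be a family. Since $\overline K$ is dense in $B^+$ \cite{Co1}, we can approximate $b$ by a basis $b'$ with coordinates in $K'\otimes A$, for a finite extension $K'/K$. We can also prescribe $b'(0)$ and $b'(1)$ to be any algebraic bases close enough to $b(0)$ and $b(1)$. By Lemma \ref{open}, $\ker T_{b'}$ is a continuous representation of $G_{K'}$ over $A$. All its fibres are semistable, with module $D$ and the given weights. By Lemma \ref{equiv}(1), its fibres at $0$ and $1$ are equivalent.

Apply this to a constant family. All algebraic bases near $b$ then give one class $f(g,b)$. This class is locally constant in $(g,b)$, and it agrees at the two ends of every family. It does not depend on $b$, because two adapted bases $b,\tilde b$ are joined by $(1-s)b+s\tilde b$, using $(**)$. By Gaussian elimination, $b$ can locally be chosen to depend continuously on $g$. So Proposition \ref{conn} applies to $f$, and $V\approx V'$.
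\end{proof}

\subsection{Reduction to ordinary representations}
We call a representation \emph{ordinary} if it is upper triangular and the Hodge--Tate weights of its diagonal characters are strictly increasing at every embedding.

\begin{cor}\label{ord}
Let $V$ have dimension $n$ and satisfy condition (2) of Theorem \ref{FM}. Let $M$ be sufficiently divisible. Over a finite extension of $K$ there are crystalline characters $\theta_0,\dots,\theta_{M-1}$, with weights strictly increasing at every embedding, and semistable ordinary representations $U_0,\dots,U_{M-1}$ of dimension $n$, such that
$$V\otimes\bigoplus_j\theta_j\ \approx\ \bigoplus_jU_j .$$
Both sides have distinct Hodge--Tate weights.
\end{cor}
\begin{proof}
We may assume that $V$ is semistable and that $\Phi$ is semisimple. If $V$ is crystalline, put $M_0=1$ and $Y=1$. Otherwise let $k_\tau$ be the difference of the progression at $\tau:K\to\bQ_p$, and let $M_0$ be divisible by all $k_\tau$. Let $Y$ be an ordinary sum of $M_0$ crystalline characters with weights
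$$a+nk_\tau b\qquad(0\le a<k_\tau,\ 0\le b<M_0/k_\tau).$$
Then the weights of $V\otimes Y$ at each $\tau$ are consecutive integers.

Write the $(\varphi,N)$-module of $V\otimes Y$ as $\bigoplus_iD_i$, where $N$ has a single Jordan block, of size $m_i$, on $D_i$. Let $\nu_i$ be the sum of the slopes of $D_i$. Let $h(m)$ be the sum of the $m$ smallest weights, averaged over $\tau$. Weak admissibility gives
$$\sum_{i\in J}\nu_i\ \ge\ h\Big(\sum_{i\in J}m_i\Big)$$
for all sets $J$, with equality for the full set. Since $h$ is convex, the right side is a supermodular function of $J$. By Shapley's theorem \cite{Sh}, the vertices of the polytope so defined are obtained by ordering the indices and handing out the weights in increasing order, $m_i$ of them to $i$. So $(\nu_i)$ is a rational convex combination of these vectors.

Take an extension of $K$ whose degree clears the denominators, and distribute the orderings, in the given proportions, among the embeddings above each $\tau$. Then $i$ receives $m_i$ consecutive integers at each embedding, with average sum $\nu_i$. Let $B_i$ be the $(m_i-1)$-th symmetric power of the Tate module of a Tate curve, twisted by a crystalline character so that it has these weights. Its slopes have sum $\nu_i$, so after an unramified twist its $(\varphi,N)$-module is $D_i$. By Theorem \ref{fil}, $V\otimes Y\approx\bigoplus_iB_i$.

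The Jordan type of $V\otimes Y$ consists of $M_0$ copies of that of $V$. So the $B_i$ can be arranged in $M_0$ groups, each of dimension $n$. Let $M=M_0M_1$ with $M_1\ge n$, and let $h_0$ exceed all differences of weights of $V\otimes Y$. Put $\bigoplus_j\theta_j=Y\otimes\bigoplus_{0\le a<M_1}\e^{-ah_0}$. For a group $B_1,\dots,B_r$ we have
$$\Big(\bigoplus_{i=1}^rB_i\Big)\otimes\bigoplus_a\e^{-ah_0}=\bigoplus_a\Big(\bigoplus_{i=1}^rB_i\otimes\e^{-[a+i]h_0}\Big),$$
where $[\ ]$ is the least non-negative residue modulo $M_1$. Within each inner sum the residues are distinct, so that sum is ordinary. These sums are the $U_j$.
\end{proof}

\section{An automorphy lifting theorem}\label{lifting}
In this section $p$ is odd, $E$ is a CM field and $F=E^+$. A polarized representation $\rho$ of dimension $d$ extends to a homomorphism $r:G_F\to\cG_d(\bQ_p)$, where $\cG_d$ is the group of \cite{CHT}. Here all multipliers equal $\e^{1-d}\delta_{E/F}^d$. A matrix is called \emph{regular} if its eigenvalues are distinct.

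\begin{thm}\label{alt}
Let $\rho,\rho':G_E\to\GL_d(\bQ_p)$ be polarized, de Rham and unramified almost everywhere. Assume the following.
\begin{enumerate}
\item[(a)] $\br^{\,\sss}\simeq\br'^{\,\sss}$, and this representation has image of order prime to $p$.
\item[(b)] Let $\mathcal R$ be the set of $g\in G_{E(\zeta_{p^\infty})}$ with $\rho(g)$ and $\rho'(g)$ both regular. Then $\rho(\mathcal R)$ and $\rho'(\mathcal R)$ each span $M_d(\bQ_p)$.
\item[(c)] $\rho|_{G_{E_w}}\approx\rho'|_{G_{E_w}}$ for every finite place $w$.
\item[(d)] $\rho'$ is attached to a regular algebraic, conjugate self-dual, cuspidal representation.
\end{enumerate}
Then $\rho$ is also attached to such a representation.
\end{thm}

\subsection{Preparations}
Let $G'$ be the kernel of $\br^{\,\sss}$ on $G_{E(\zeta_p)}$. After enlarging $L$ there is a $G_E$-invariant norm with $\|\rho(g)-1\|<1$ for $g\in G'$. Its dual under the polarization has the same properties. So does the midpoint of these two norms, which is their geometric mean on a common orthogonal basis. The midpoint is self-dual. We may therefore assume that $r$ takes values in $\cG_d(\cO)$, with reduction of order prime to $p$, and likewise for $r'$.

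The two reductions are isomorphic on $G_E$, and their pairings differ by a self-adjoint automorphism. As $p$ is odd, a polynomial in this automorphism is a square root of it. So we may assume that $\overline r=\overline r'$.

We shall make solvable totally real base changes with prescribed completions at finitely many places \cite[Lemma 4.1.2]{CHT}. They can be chosen so as not to shrink the image of a given homomorphism to a compact $p$-adic analytic group, because the Frattini subgroup of such a group is open. We always choose them in this way for $(r,r',\e)$.

We may thus assume that $E/F$ is unramified at all finite places, that $4\mid[F:\Q]$, and that there is a finite set $S$ of places of $F$ with the following properties. It contains the places above $p$ and at least one other place, and $r,r'$ are unramified outside it. Each $v\in S$ splits as $\tilde v\tilde v^c$ in $E$. At $\tilde v$, the representations $\rho$ and $\rho'$ lie on a common component of $R_{E_{\tilde v}}$.

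Let $A$ be the completed tensor product of the rings of these components and of $\cO[[s]]$. It is a domain \cite[Lemma 3.3]{BLGHT}, and it carries local representations $r_v$ for $v\in S$. Let $x,x':A\to\cO$ be the points given by $(\rho,s=0)$ and $(\rho',s=\varpi)$. Put $I=\ker x\cap\ker x'$. Then $A/I=\cO\times_\F\cO$, and $r_0=(r,r')$ takes values in $\cG_d(A/I)$.

\subsection{An approximate family}
Choose ideals $I=J_0\supset J_1\supset\cdots$, cofinal with the $\fm_A^jI$, such that $J_m/J_{m+1}\simeq\F$.

\begin{lem}\label{approx}
There is a tower $F=F_0\subset F_1\subset\cdots$ of solvable totally real extensions, split at $S$, with compatible homomorphisms $r_m:G_{F_m}\to\cG_d(A/J_m)$ satisfying the following.
\begin{enumerate}
\item $r_m$ is unramified outside $S$. At each place above $v\in S$ it is the reduction of a conjugate of $r_v$.
\item The image of $(r_m,\e)$ maps onto the image of $(r_0,\e)$ and contains $(1+M_d(I/J_m))\times\{1\}$.
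\end{enumerate}
\end{lem}
\begin{proof}
The module $\ad\overline r(1)$ is split by an extension of degree prime to $p$. So a class in $H^1(F_m,\ad\overline r(1))$ which is trivial at almost all places is zero. By Poitou--Tate duality, $H^2(F_m,\ad\overline r)$ satisfies the Hasse principle, and $H^1(F_m,\ad\overline r)$ surjects onto any finite product of local groups.

By (1), $r_m$ lifts to $A/J_{m+1}$ at every place, hence globally. Twist the lift by a cocycle to obtain the condition at $S$. Arrange at the same time that the inertia groups at some auxiliary places, split in the field cut out by $\overline r$ and $\zeta_p$, generate $1+M_d(J_m/J_{m+1})$. Outside $S$ the lift is ramified at finitely many places, with finite inertia images. Remove this ramification by a base change $F_{m+1}/F_m$ which is split at $S$ and preserves the image of the lift together with $\e$.
\end{proof}

By (b), choose finitely many elements of $\mathcal R$ whose images span $M_d$ under both $\rho$ and $\rho'$. Lift their images under $r_0$ to matrices $g_i\in\GL_d(A)$. There is $\mathfrak d\in A$, nonzero at $x$ and $x'$, which is divisible by the discriminants of the characteristic polynomials of the $g_i$ and satisfies $\mathfrak dM_d(A)\subset\sum_iAg_i$.

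There is also $z\in G_E$ with $\rho(z)$ and $\rho'(z)$ scalar and $\e(z)\ne1$. Otherwise the Lie algebra of the joint projective image would have a trivial quotient as a $G_E$-module. But it lies in the semisimple module $\mathfrak{pgl}_d\oplus\mathfrak{pgl}_d$, which has no invariants.

\begin{lem}\label{A0}
There is a local homomorphism from $A$ to a complete Noetherian local domain $A_0$, to which $x$ and $x'$ extend, with the following properties. The characteristic polynomials of the $g_i$ split over $A_0$, the element $\mathfrak d$ divides a power of $p$, and a power of $\fm_A$ maps into $pA_0$.
\end{lem}
\begin{proof}
Replace $A$ by a finite normal extension over which the polynomials split, and lift $x$ and $x'$. Its rigid generic fibre is normal and connected, hence so is the complement of $\mathfrak d=0$ \cite[Section 2]{Con}. Let $a_1,\dots,a_u$ generate $\fm_A$. This complement is the increasing admissible union of the generic fibres of the rings
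$$A_j=A[[Y,Z_1,\dots,Z_u]]/(\mathfrak dY-p^j,\ pZ_i-a_i^j).$$
So for large $j$ the points $x,x'$ lie on one connected component of the normal scheme ${\rm Spec}\,A_j[1/p]$. Let $A_0$ be the image of $A_j$ in the ring of this component.
\end{proof}

Let $I_0\subset A_0$ be the intersection of the kernels of $x$ and $x'$. Choose $e\ge1$ such that $\mathfrak d$ and $\e(z)-1$ divide $p^e$ in $A_0$, and put $b=5e+1$. These constants do not depend on $m$. Now fix $m$ with $J_mA_0\subset p^{b+4e}I_0$. Replace $F$ and $E$ by $F_m$ and $EF_m$, and $S$ by the set of places above it. The fields stay fixed from now on.

\subsection{Taylor--Wiles places}

\begin{prop}\label{family}
For every large $N$ there are a set $Q=Q_N$ of places of $F$, of size independent of $N$, and a homomorphism
$$\tilde r:G_{F,S\cup Q}\lra\cG_d(A_0/p^NI_0)$$
which specializes to $r$ at $x$ and to $r'$ at $x'$, with the following properties.
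\begin{enumerate}
\item At $v\in S$, $\tilde r$ is the reduction of a conjugate of $r_v$.
\item Each $v\in Q$ splits in $E$, and $q_v\equiv1\pmod{p^N}$. Modulo $p^N$, the characteristic polynomials of $\tilde r$ on $G_{E_{\tilde v}}$ are those of a sum of tame characters $\chi_{v,1},\dots,\chi_{v,d}$, which are unramified at $x$ and at $x'$.
\item For $v\in Q$, the discriminants of $\rho({\rm Frob}_{\tilde v})$ and $\rho'({\rm Frob}_{\tilde v})$ divide $p^e$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Choice of $Q$.} Let $W=M_d(I_0/p^bI_0)$, with the adjoint action through $r_m$, and let $W^*$ be its discrete Tate dual. Poitou--Tate duality applies to $W$ by passage to the limit. The field $K$ cut out by $r_m\bmod p^bA_0$ and $\zeta_{p^b}$ is finite over $F$, by Lemma \ref{A0}. So is its maximal abelian extension $K^\sharp$ of exponent $p^b$ unramified outside $S$.

Let $K_\infty$ be the field cut out by $(r_m,\e)$. By Lemma \ref{approx}(2) there are $\gamma_i\in G_{E(\zeta_{p^\infty})}$ with $r_m(\gamma_i)=g_i$. For each $i$, and each $\kappa$ in the image of $G_{K_\infty}$ in $\Gal(K^\sharp/F)$, choose a place which splits in $E(\zeta_{p^{N+b}})$ and has Frobenius $\gamma_i\kappa$ in $\Gal(K^\sharp/F)$. These places, taken distinct, form $Q$. Then (3) holds. We claim that $p^{2e}$ kills
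$$H^*=\ker\Big(H^1(G_{F,S\cup Q},W^*)\to\bigoplus_{v\in Q}H^1(F_v,W^*)\Big).$$

A cocycle $\xi$ with class in $H^*$ is unramified at $Q$, so it factors through $\Gal(K^\sharp/F)$. It satisfies $\xi(\gamma_i\kappa)\in(\gamma_i-1)W^*$ for all $\kappa\in G_{K_\infty}$. Hence $\xi(\kappa)\in(\gamma_i-1)W^*$, and $\xi(\kappa)$ annihilates the $\gamma_i$-invariant submodule $g_iI_0$ of $W$. The sum of these submodules contains $p^eW$. So $p^e\xi$ is inflated from $\Gal(K_\infty/F)$. By Lemma \ref{approx}(2), $\Gal(K_\infty/E)$ has a central element which acts on $W^*$ by $\e(z)$. Therefore $p^e$ kills the inflated classes, and the claim follows.

By duality, $p^{2e}$ kills the locally trivial classes in $H^2(G_{F,S\cup Q},W)$. It also kills the cokernel of
\begin{equation}\label{res}
H^1(G_{F,S\cup Q},W)\lra\bigoplus_{v\in S}H^1(F_v,W).
\end{equation}

\emph{Successive approximation.} Call a homomorphism $G_{F,S\cup Q}\to\cG_d(A_0/p^kI_0)$ \emph{good} if it satisfies (1), if it is congruent to $r_m$ modulo $p^bI_0$, and if at each $v\in Q$ the images of Frobenius and of a generator of tame inertia lift to commuting matrices $\Phi_v,\Theta_v\in\GL_d(A_0)$. For $k=b+4e$, the homomorphism $r_m$ is good. Suppose that we have a good one for some $k$ with $b+4e\le k<N$. We construct one for $k+1$.

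For $j\ge b$, the kernel of reduction from level $p^{j+b}I_0$ to level $p^jI_0$ is identified with $W$, because $A_0$ has no $p$-torsion. Under these identifications, lowering $j$ by $2e$ induces multiplication by $p^{2e}$ on $W$.

Our homomorphism lifts to level $k+b$ at each place of $S\cup Q$. At $Q$ this uses $q_v\equiv1\pmod{p^{N+b}}$. So $p^{2e}$ kills the global obstruction. Hence the reduction to level $k-2e$ lifts to level $k+b-2e$. At $S$, this lift differs from the prescribed local lifts by an element of the target of (\ref{res}). Lower both levels by $2e$ once more. The difference then comes from a global class, and we twist it away. We obtain a homomorphism of level $k+b-4e$ which satisfies (1) and agrees with the given one at level $k-4e\ge b$.

At $v\in Q$ choose any lifts $\Phi_v,\Theta_v$ of the new matrices. By the tame relation they commute modulo $p^{k+b-4e}I_0$. The matrix $\Phi_v$ is congruent to some $g_i$ modulo $p^b$, so its discriminant divides $p^e$. Let $\alpha_1,\dots,\alpha_d$ be its eigenvalues, and put $P(Y)=\prod_{i\ne j}(Y-\alpha_i+\alpha_j)$. The matrix $P(0)^{-1}P(\ad\Phi_v)\Theta_v$ commutes with $\Phi_v$. It is congruent to $\Theta_v$ modulo $p^{k+b-5e}I_0=p^{k+1}I_0$. So the reduction to level $k+1$ is good.

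We arrive at a good $\tilde r$ of level $N$. By Hensel's lemma the $\alpha_j$ lie in $A_0$. The projectors onto the eigenlines of $\Phi_v$ have denominator dividing $p^e$, so $\Theta_v$ acts on these lines by elements of $1+pI_0$. This gives the characters in (2).
\end{proof}

\subsection{Automorphic forms}
We use the setting of \cite[Section 3.3]{CHT} and \cite[Sections 2--4]{NT}. Take a definite unitary group of rank $d$ for $E/F$ which is quasi-split at all finite places, and take the weight given by $\rho'$. Let $U$ be a sufficiently small level at which $\rho'$ occurs, of Iwahori type above $p$ and hyperspecial outside $S$. Write $\mathcal A(U)$ for the $\cO$-module of algebraic automorphic forms.

Let $\Delta$ be the maximal $p$-quotient of $\prod_{v\in Q}(\F_v^\times)^d$. Let $U_0(Q)$ be of Iwahori type at $Q$, and let $U_1(Q)$ be the kernel of $U_0(Q)\to\Delta$. Then $\mathcal A(U_1(Q))$ is free over $\cO[\Delta]$, with coinvariants $\mathcal A(U_0(Q))$.

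Let $R_Q$ classify the conjugate self-dual determinants of $G_{E,S\cup Q}$ which lift that of $\br$ and are semistable at $p$, with weights in a fixed large interval, in the sense of \cite[Section 2]{NT}. Let $P$ classify such a determinant together with a decomposition, at each $v\in Q$, into $d$ characters lifting the $\overline\chi_{v,j}$. By class field theory $P$ is an $\cO[\Delta]$-algebra. By local-global compatibility it acts on a localization $H$ of $\mathcal A(U_1(Q))$. The characters act through the Hecke operators of the diagonal torus at $Q$.

A finite quotient of $R_{E_{\tilde v}}$ is a quotient of its image at finitely many points, so it satisfies the semistability condition. Hence $\tilde r$ and the $\chi_{v,j}$ define a homomorphism
$$\gamma:P\lra A_N:=A_0/\fm_{A_0}^N .$$
The representation $\rho'$, with the ordering of Frobenius eigenvalues given by $x'$, defines a point $y':P\to\cO$ which lifts $x'\circ\gamma$. The unramified components of a cuspidal representation are irreducible principal series, so every ordering occurs at Iwahori level. Thus there is a surjection $\lambda:H\to\cO$ which is $P$-linear through $y'$.

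\begin{lem}\label{cot}
The length of $\Omega=\widehat\Omega_{P/\cO[\Delta]}\otimes_{P,y'}\cO$ is bounded independently of $N$, for $N$ large.
\end{lem}
\begin{proof}
Let ${\rm Sel}_Q\subset H^1(G_{F,S\cup Q},\ad r'/p^N)$ consist of the classes which are semistable at $p$ in the above sense. We need three results of Newton and Thorne. The number of generators of $R_Q$ is bounded in terms of $|Q|$. The trace map from ${\rm Sel}_Q$ to the derivations $R_Q\to\cO/p^N$ at $y'$ has kernel and cokernel killed by a power of $p$ which depends only on $r'$. Both are proved in \cite[Section 2]{NT}. Finally, (b) implies that $\rho'(G_{E(\zeta_{p^\infty})})$ is enormous, so the adjoint Bloch--Kato Selmer group of $\rho'$ vanishes \cite[Theorem A]{NT}. By \cite[Section 2]{NT} this means that the cotangent module of $R_\emptyset$ at $\rho'$ is finite. So ${\rm Sel}_\emptyset$ has bounded exponent.

The number of generators of $\Omega$ is bounded. It therefore suffices to bound the order of an $\cO[\Delta]$-derivation $\partial:P\to\cO/p^N$. On $R_Q$, a bounded multiple of $\partial$ comes from some $\xi\in{\rm Sel}_Q$. Let $v\in Q$, put $\Phi=\rho'({\rm Frob}_{\tilde v})$, and let $\sigma$ be in the inertia group. Since $q_v\equiv1\pmod{p^N}$, the matrix $\xi(\sigma)$ commutes with $\Phi$. Since $\partial$ kills $\Delta$, the deformed determinant is unramified on $G_{E_{\tilde v}}$, so ${\rm tr}(\xi(\sigma)\Phi^j)=0$ for all $j$. The discriminant of $\Phi$ divides $p^e$, so these two conditions bound the order of $\xi(\sigma)$.

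Thus a bounded multiple of $\xi$ lies in ${\rm Sel}_\emptyset$, and a bounded multiple of $\partial$ vanishes on $R_Q$. The remaining generators of $P$ are roots of the characteristic polynomials of the ${\rm Frob}_{\tilde v}$. One more factor $p^e$ kills the values of $\partial$ on them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alt}]
\emph{A family of eigenforms.} We use the classical inclusion of the K\"ahler different in the Noether different. Let $J$ be the kernel of the multiplication map $P\ho_{\cO[\Delta]}P\to P$. Its fibre at $(y',y')$ is $\Omega$. The Fitting ideal of $J$ annihilates $J$ and commutes with base change. By Lemma \ref{cot} there is therefore $\beta\in P\ho_{\cO[\Delta]}P$ such that $\beta J=0$ and $(y',y')(\beta)$ has bounded valuation.

The ring $P\ho_{\cO[\Delta]}P$ acts on $H\otimes_{\cO[\Delta]}A_N$, the second factor acting through $\gamma$. Choose $h\in H$ with $\lambda(h)=1$, and put $\mathcal F_N=\beta(h\otimes1)$. Since $\beta J=0$,
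\begin{equation}\label{eigen}
(T\otimes1)\mathcal F_N=(1\otimes\gamma(T))\mathcal F_N\qquad(T\in P).
\end{equation}
Moreover $(\lambda\otimes x')\mathcal F_N=(y',y')(\beta)\bmod\varpi^N$.

\emph{Specialization at $x$.} Let $\mathfrak c_N\subset A_0$ be the preimage of the ideal generated by the coordinates of $\mathcal F_N$ in an $\cO[\Delta]$-basis of $H$. Each $A_j:=A_0/\fm_{A_0}^j$ has finitely many ideals. After passing to a subsequence, there is thus an ideal $\mathfrak c$ of $A_0$ such that, for each $j$, we have $\mathfrak c_NA_j=\mathfrak cA_j$ for all large $N$. The bound on $(y',y')(\beta)$ shows that $\mathfrak c\ne0$.

As $A_0$ is a domain, $\mathfrak c$ is a faithful finite $A_0$-module. Hence there is a surjection $\omega:\mathfrak c\to\cO$ which is $A_0$-linear through $x$. Fix $a\ge1$. By the Artin--Rees lemma, $\omega\bmod p^a$ factors through $\mathfrak cA_j$ for some $j$. For large $N$, the image of $\mathcal F_N$ modulo $\fm_{A_0}^j$ lies in $H\otimes_{\cO[\Delta]}\mathfrak cA_j$, and its coordinates generate $\mathfrak cA_j$. The point $x\circ\gamma$ is trivial on $\Delta$. So applying $1\otimes\omega$ gives an element
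$$f\in\mathcal A(U_0(Q))/p^a$$
which is not divisible by $\varpi$. By (\ref{eigen}), $f$ is an eigenvector with the eigenvalues of $\rho$, for the unramified Hecke operators and for the torus operators at $Q$.

\emph{Removing $Q$.} For $v\in Q$ we have $q_v\equiv1\pmod{p^a}$, so the Iwahori--Hecke algebra modulo $p^a$ is the group algebra of $\Z^d\rtimes S_d$. The standard generators $t_{v,i}$ of $\Z^d$ act on $f$ by the eigenvalues $\alpha_{v,i}$ of $\rho({\rm Frob}_{\tilde v})$. The trace of $f$ to level $U$ is $f'=\sum_{w\in S_d^Q}wf$. The operator
$$\prod_{v\in Q}\prod_{i\ne j}(t_{v,i}-\alpha_{v,j})$$
kills $wf$ for $w\ne1$, and it multiplies $f$ by a divisor of $p^{e|Q|}$. So the annihilator in $\cO$ of $f'\in\mathcal A(U)/p^a$ is contained in $p^{a-e|Q|}\cO$.

Consider a polynomial relation among finitely many unramified Hecke operators on $\mathcal A(U)$. For large $N$, the set $Q_N$ avoids the places involved. So the eigenvalues given by $\rho$ satisfy the relation modulo $p^{a-e|Q|}$. As $a$ is arbitrary and $|Q|$ is fixed, they satisfy it exactly. Thus $\rho$ is attached to an eigenform in $\mathcal A(U)$. Its base change to $\GL_d(\A_E)$ is cuspidal because $\rho$ is irreducible. Solvable descent finishes the proof.
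\end{proof}

\section{Residually scalar representations}\label{scalar}
We now prove Theorem \ref{FM}. Until Section \ref{other} we assume that $K=E$ is CM with $\zeta_p\notin E$, and we put $F=E^+$. Let $\mu$ be the multiplier of $\rho$. Let $E_1$ be a solvable CM extension of $F$, containing $E(\zeta_p)$, over which $\br^{\,\sss}$ is scalar.

\subsection{Auxiliary data}
Let $S$ be a finite set of places of $F$ containing those above $p$ and those where $\rho$ or $E$ ramifies. Take $M\ge2$ as in Corollary \ref{ord} for all places above $p$, and put $d=nM$. After a solvable base change which keeps $\zeta_p\notin E$, each $v\in S$ splits as $\tilde v\tilde v^c$. We may also assume that the following representations of $G_{E_{\tilde v}}$ are defined, semistable and residually trivial. For $v\mid p$, they are the $\theta_{v,j}$ and $U_{v,j}$ of Corollary \ref{ord}. For $v\nmid p$, they are $U_{v,j}=\rho|_{G_{E_{\tilde v}}}$.

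Fix $a$ with $p^a>d$. For each subgroup of $\Z/M$ choose a place $u\notin S$ which splits in $E_1(\zeta_{Mp^a})$, and let $T_1$ be the set of these distinct places. By the Grunwald--Wang theorem there is a totally real extension $F'/F$ with group $\Z/M$, split at $S$, in which the decomposition and inertia groups at $u\in T_1$ both equal the corresponding subgroup. Put $E'=EF'$. Then $\zeta_p\notin E'$. Number the places $w_{v,0},\dots,w_{v,M-1}$ above each $\tilde v$ by means of the action of $\Z/M$.

By \cite[Lemma A.2.5]{BLGGT} there is a character $\theta$ of $G_{E'}$ with $\theta\theta^c\mu=\e^{1-d}$ which agrees with $\theta_{v,j}$ on inertia at $w_{v,j}$ for $v\mid p$.

Let $\overline s:G_F\to\GL_n(\F)$ be induced from a quadratic character of a cyclic extension of degree $n$, with the following properties. Its splitting field $F_s$ is totally real, split at $S\cup T_1$ and linearly disjoint from $E'E_1(\zeta_{p^\infty})$, and its image is $\{\pm1\}\wr\Z/n$. To achieve this, let the cyclic extension be totally ramified at a new place, and let the character be ramified at just one place above a new split place. Then $\overline s(G_{E'(\zeta_p)})$ is irreducible and of order prime to $p$, hence adequate.

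Let $\widetilde\omega$ be the Teichm\"uller lift of $\overline\e$, and put $\mu_0=(\e\widetilde\omega^{-1})^{1-d}\delta_{E'/F'}$. The standard symmetric form makes $\overline s|_{G_{E'}}$ polarized, with multiplier $\overline\mu_0$. By \cite[Lemma A.2.5]{BLGGT}, the inducing character has an algebraic lift whose induction is polarized with multiplier $\mu_0$, and is ordinary at $w_{v,j}$ with the weights of $U_{v,j}$. So $\overline s|_{G_{E'}}$ has an ordinary automorphic lift. After a solvable base change, split at $S\cup T_1$ and disjoint from all the fields above, this lift is unramified outside $S$.

Finally, let $T_2$ be a finite set of further places, split in $E'(\zeta_{p^a})$, whose Frobenius elements meet every conjugacy class of $\Gal(F_s/F)$. For $u\in T_1\cup T_2$ fix a place $\tilde u$ of $E$ above $u$. The completions of $E'$ at the places $w\mid\tilde u$ coincide. Fix a character $\xi$ of order $p^a$ of their inertia group. For each $w\mid\tilde u$, lift $\overline s|_{G_{E'_w}}$ to a sum of characters whose restrictions to inertia are powers of $\xi$. Choose these powers to be all distinct, even as $w$ varies over the places above $\tilde u$.

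\subsection{An ordinary automorphic representation}

\begin{prop}\label{seed}
There is a strongly irreducible automorphic lift $\Sigma$ of $\overline s|_{G_{E'}}$, polarized with multiplier $\mu_0$, with the following properties. It satisfies $\Sigma\approx U_{v,j}$ at $w_{v,j}$, it has the chosen inertial types above $T_1\cup T_2$, and it is unramified outside $S\cup T_1\cup T_2$.
\end{prop}
\begin{proof}
Consider the polarized deformations which lie on the own component of $U_{v,j}$ at $w_{v,j}$, and on a component through the chosen lift at each $w\mid\tilde u$. Above $p$ these components consist of semistable ordinary points, since the ordinary locus is a union of components \cite[Section 1.4]{BLGGT}. Away from $p$, the semisimplified inertial type is constant on components.

The deformation ring has dimension at least one, since the weights are regular and the multiplier is totally odd \cite[Proposition 1.5.1]{BLGGT}. The residual representation is adequate and has an ordinary automorphic lift, and $\zeta_p\notin E'$. Under these conditions Thorne proves that the semistable ordinary deformation ring is finite over $\cO$, and that its points are automorphic \cite[Theorems 10.2 and 9.1]{Th}. So our ring has an automorphic point $\Sigma$. Locally $\Sigma$ lies on only one component, whence $\Sigma\approx U_{v,j}$.

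The weights of $\Sigma$ are distinct, so its restriction to an open normal subgroup is multiplicity free. The group $G_{E'}$ permutes the constituents transitively, and $\Sigma$ is induced from a stabilizer. Then $\overline s$ is induced from the same subgroup, so $\ker\overline s$ fixes each constituent. In particular, the inertia group at a place $w$ above $T_2$ does. So each constituent is a sum of inertial eigenlines, and is fixed by the whole decomposition group at $w$. The conjugates of these groups generate $G_{E'}$ modulo $\ker\overline s$. Hence there is only one constituent.
\end{proof}

\subsection{Comparison of two inductions}
Put $E_2=E_1F_s$ and $E_2'=E_2E'$. On $G_{E_2'}$, the representation $\Sigma$ is residually trivial, and $\rho\otimes\theta$ has scalar residual semisimplification. Divide $\theta|_{G_{E_2'}}$ by the Teichm\"uller lift of this scalar character. This does not change $\theta\theta^c$, because $\zeta_p\in E_2$. Put
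$$R=\Ind_{G_{E_2'}}^{G_{E_2}}(\rho\otimes\theta)=\rho\otimes\Ind\,\theta,\qquad R'=\Ind_{G_{E_2'}}^{G_{E_2}}\Sigma .$$
Both are polarized with the multiplier of Section \ref{lifting}. Both have distinct weights, so both are irreducible. We check the hypotheses of Theorem \ref{alt}.

Both residual semisimplifications consist of $n$ copies of the semisimplified regular representation of $\Z/M$. This gives (a). Condition (c) holds above $S$ by Corollary \ref{ord} and Proposition \ref{seed}, and elsewhere both representations are potentially unramified. Condition (d) follows from base change and automorphic induction.

For (b), let $\mathbf G\supset\mathbf H$ be the Zariski closures of the images of $G_{E_2}$ and $G_{E_2(\zeta_{p^\infty})}$ under $(R,R')$. The group $\mathbf G$ is reductive and $\mathbf G/\mathbf H$ is abelian. So ${\rm Lie}\,\mathbf H$ has a complement in ${\rm Lie}\,\mathbf G$ on which $\mathbf G$ acts trivially. By Schur's lemma, $\mathbf G^0$ and $\mathbf H^0$ agree up to pairs of scalars. The $M$ blocks of $R$ are irreducible and pairwise non-isomorphic under $\mathbf G^0$, hence under $\mathbf H^0$. The same holds for $R'$. Thus a component of $\mathbf H$ above $\sigma\in\Z/M$ spans, in either representation, all matrices which permute the blocks by $\sigma$. It therefore suffices to find, for each $\sigma$, such a component containing an element regular in $R$ and an element regular in $R'$. The Galois elements which are regular in both are then dense in that component.

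Let $\sigma$ have order $k$, and let $u\in T_1$ correspond to $\langle\sigma\rangle$. Let $g\in G_{E_2(\zeta_{p^\infty})}$ be an inertia element at $\tilde u$ which generates tame inertia and maps to $\sigma$. The eigenvalues of $R'(g)$ are the $k$-th roots of $d/k$ distinct powers of $\xi(g^k)$. So $R'(g)$ is regular.

Let $G_0\subset G_{E_2'}$ be an open subgroup which maps into $\mathbf G^0$. For $h\in G_0$, the eigenvalues of $(\Ind\,\theta)(gh)$ are the $k$-th roots of
$$\theta^{\gamma}(g^k)\prod_{\delta\in\langle\sigma\rangle}\theta^{\gamma\delta}(h),$$
where $\gamma$ runs over the cosets of $\langle\sigma\rangle$. The products are characters with distinct Hodge--Tate weights, because the weights of $\theta_{v,j}$ increase with $j$. So we can choose $h$ with $(\Ind\,\theta)(gh)$ regular.

Now multiply $h$ by elements of $[G_0,G_0]$. This does not change $(\Ind\,\theta)(gh)$. Up to scalars, $\rho(gh)=\rho(h)$ then runs through a dense subset of the connected monodromy group of $\rho$, since $\rho$ is strongly irreducible. By Sen's theorem this group contains a Hodge--Tate cocharacter, so a maximal torus has $n$ distinct weights. Hence the ratios of eigenvalues of $\rho(gh)$ can be made to avoid any finite set, and $R(gh)$ can be made regular. So $g\mathbf H^0$ has the required property.

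By Theorem \ref{alt}, $R$ is automorphic. Hence so is $(\rho\otimes\theta)|_{G_{E_2'}}$, and so is $\rho$.

\subsection{The remaining base fields}\label{other}
If $K$ is totally real, choose a quadratic CM extension $E$ with $\zeta_p\notin E$. If $(\ ,\ )$ is the alternating form, then $(x,\rho(c)y)$ is a symmetric pairing which polarizes $\rho|_{G_E}$. Apply the case just proved, and descend.

Finally let $n=2$, let $K$ be any CM field, and put $F=K^+$. Transpose inverse is an inner automorphism of ${\rm PGL}_2$. So the polarization extends the projective representation of $\rho$ to $G_F$, and complex conjugations have nontrivial image because the pairing is symmetric. By Tate's theorem this extension lifts to $\rho_0:G_F\to\GL_2(\bQ_p)$, with totally odd determinant of finite order. Write $\rho=\rho_0|_{G_K}\otimes\eta$.

Let $k_\tau$ be the difference of the two weights of $\rho$ above an embedding $\tau$ of $F$. Take a quadratic CM extension $E/F$ with $\zeta_p\notin E$. Choose a character $\eta_0$ of $G_E$ whose square is algebraic, with weights $k_\tau$ and $-k_\tau$ at the two embeddings above $\tau$. On $G_{EK}$ the character $(\eta_0/\eta)^2$ is algebraic with even weights, so $\eta_0/\eta$ is algebraic. Hence $\rho_0|_{G_E}\otimes\eta_0$ satisfies the hypotheses of the case already proved, and it is automorphic. Base change to $EK$, twist by $\eta/\eta_0$, and descend to $K$. This completes the proof of Theorem \ref{FM}. \qed

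\section{Automorphy of the quintic threefolds}\label{quintic}
Let $F$, $\psi$ and $\phi$ be as in Theorem \ref{main}, and put $E=F(\zeta_5)$.

\subsection{The eigenspaces modulo 5}
Decompose $H^3_{\rm et}(X_{\bQ},\bQ_5)=\bigoplus_\chi H_\chi$ under $\Gamma$. Each $H_\chi$ belongs to a compatible system of representations of $G_E$, pure of weight $3$. We recall its description from \cite[Sections 3 and 5]{Ka}. A character $\chi$ is given by $(a_i)\in(\Z/5)^5$ with sum $0$, modulo the diagonal. The Hodge--Tate weights of $H_\chi$ are the numbers $\sum_i\langle a_i/5\rangle-1$, where $(a_i)$ runs over the representatives with no zero entry and $\langle\ \rangle$ is the fractional part.

Up to permutation, a nontrivial $\chi$ is represented by $(0,1,2,3,4)$, $(0,0,0,a,-a)$ or $(0,0,a,a,3a)$, with $a\ne0$. In the first case $H_\chi=0$. In the other cases $H_\chi$ has rank two, with weights $1$ and $2$. For $\phi=1$, the local system $H_\chi$ on the $\psi$-line is the pullback of a hypergeometric one. The monodromy group of the latter is generated by two matrices whose difference has rank one and whose eigenvalues are fifth roots of unity.

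\begin{lem}\label{five}
For every $\chi$, the residual semisimplification of $H_\chi$ is trivial on $G_E$.
\end{lem}
\begin{proof}
First let $\phi=1$, and allow $E$ to be any number field containing $\zeta_5$ and $\psi$. By Lemma \ref{levelt}(2), the residual geometric monodromy group is unipotent. So the semisimplified residual sheaf is constant, and we may take $\psi=0$. On the Fermat quintic the Frobenius eigenvalues are $q^{-1}\prod_{i=0}^4(-G_i)$, where the $G_i$ are Gauss sums of characters of order $5$. Modulo a prime above $5$ we have $-G_i\equiv1$ and $q\equiv1$, which gives the claim.

In general $X$ becomes a fibre with $\phi=1$ over $E(\phi^{1/5})$. This is a Galois $5$-extension of $E$, so the image of $G_E$ is still a pro-$5$ group.
\end{proof}

\subsection{The pieces of rank two}
Let $\chi\ne1$ with $H_\chi\ne0$. A complex conjugation carries $H_\chi$ to $H_{\chi^{-1}}$. So $x\cup cy$ is a perfect symmetric pairing on $H_\chi$, which makes it polarized with multiplier $\e^{-3}$.

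If $H_\chi$ is strongly irreducible, it is automorphic by Theorem \ref{FM} and Lemma \ref{five}. Otherwise, as its weights are distinct, its semisimplification is a sum of algebraic characters or is induced from one over a quadratic extension. It is again automorphic.

The cyclic group $\Gal(E/F)$ acts freely on the nontrivial characters. So $\bigoplus_{\chi\neq1}H_\chi$ is a sum of representations $\Ind_{G_E}^{G_F}H_\chi$, and it is automorphic over $F$.

\subsection{The mirror}
Let $\rho=V_5^{\sss}$. On a small open subgroup, $\rho$ is a sum of distinct strongly irreducible constituents. They are permuted by $G_F$, and by the duality $\sigma\mapsto\sigma^\vee\otimes\e^{-3}$, which commutes with $G_F$. A self-dual constituent is symplectic, so it has even dimension. Hence each constituent has dimension $1$, $2$ or $4$.

If there is one of dimension $4$, then Theorem \ref{FM} applies, by Lemma \ref{five}. The constituents of dimension $1$ form at most two dual pairs, so $G_F$ permutes them through a $2$-group. Their sum is therefore a sum of inductions of algebraic characters along towers of quadratic extensions, and it is automorphic.

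Let $\sigma$ be a constituent of dimension $2$, with stabilizer $G_{F_1}$. Then $[F_1:F]\le2$, and it suffices to prove that $\sigma$ is automorphic over $F_1$.

Suppose first that $\sigma$ is not self-dual. Its set of weights at any embedding is then disjoint from its image under $h\mapsto3-h$. So no weight of $\det\sigma$ equals $3$. But $\det\sigma$ is an algebraic character which is pure of weight $6$. Hence $F_1$ has no real place, and it is a quadratic CM extension of $F$. The pairing $x\cup cy$ polarizes $\sigma$, and Theorem \ref{FM} applies.

Suppose next that $\sigma$ is self-dual, so that $\det\sigma=\e^{-3}$. Theorem \ref{FM} applies again, thanks to the following lemma.

\begin{lem}
If $\sigma$ is self-dual, then $F_1$ is totally real.
\end{lem}
\begin{proof}
Suppose not. Then $\rho=\Ind\,\sigma$. At a given embedding, $\sigma$ and its conjugate have weights $\{0,3\}$ and $\{1,2\}$ in some order. So the Zariski closure of the image of $\rho$ contains ${\rm SL}_2\times{\rm SL}_2$.

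By Patrikis and Taylor \cite{PT}, a pure, regular, symplectic compatible system with totally odd multiplier becomes, over some totally real field $F'$, a sum of systems attached to regular algebraic cuspidal representations. Since $F_1\not\subset F'$, the restriction $\rho|_{G_{F'}}$ is irreducible. It is therefore attached to a single cuspidal $\pi$, which is invariant under the quadratic character of $F_1F'/F'$. By \cite{AC}, $\pi\otimes|\det|^{-3/2}$ is induced from a cuspidal representation $\pi_1$ of $\GL_2(\A_{F_1F'})$.

At a complex place, the parameter of $\pi_1$ is $z^{-a}\overline z^{\,a-3}\oplus z^{-b}\overline z^{\,b-3}$, with $\{a,b,3-a,3-b\}=\{0,1,2,3\}$. In particular $a+b\ne3$.

The central character of $\pi_1$ is algebraic. Let $\omega$ be the associated $5$-adic character. At almost all places which are split over $F'$, $\omega({\rm Frob})$ is an eigenvalue of $\wedge^2\rho({\rm Frob})$. By Chebotarev's theorem, the same holds on the Zariski closure of the image of $(\rho,\omega)$. Translation by ${\rm SL}_2\times{\rm SL}_2$ does not change $\omega$, and the only eigenvalue of $\wedge^2\rho$ which it does not move is $\e^{-3}$. So $\omega=\e^{-3}$ and $a+b=3$, a contradiction.
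\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have shown that $V_5$ and $\bigoplus_{\chi\ne1}H_\chi$ are automorphic over $F$. By compatibility the same holds for every $\ell$. The $L$-function is a product of $L$-functions of cuspidal representations of rank at least two, and of algebraic Hecke characters of odd weight. All of these are entire and satisfy functional equations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{siegel}]
Part (1) follows from Theorems \ref{main} and \ref{image}(1).

Each cuspidal summand of $\Pi$ is a twist of a regular algebraic representation, so it has a $2$-adic Galois representation. For $F_{20}$, $A_5$ and $S_5$, the representation $\br_{\psi,\phi,2}$ is absolutely irreducible \cite[Theorem 1.1]{TY}, so $\Pi$ is cuspidal.

A cuspidal $\Pi$ is self-dual. Its parameter at a real place is the sum of the inductions of $z/|z|$ and $(z/|z|)^3$, which preserves no symmetric form. So $\Pi$ is of symplectic type. By \cite{GT} it defines a packet of $\GSp_4(\A_F)$ all of whose members are cuspidal automorphic. Choose the holomorphic discrete series of weight $(3,3)$ at each real place, and the unramified member wherever $\Pi$ is unramified. By local-global compatibility, this includes all places of good reduction.
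\end{proof}

\subsection{Examples}
Every separable trinomial $x^5+ax+b$ over $F$ with $b\neq0$ equals $\phi^{-1}x^5f_{\psi,\phi}(1/x)$, where $\phi=4/b$ and $\psi=-4a/(5b)$. So Corollary \ref{siegel}(1) is a reciprocity law for all such trinomials.

For $x^5-x-1$, the form obtained in \cite{TY} lives over $\Q(\sqrt{19\cdot151})$, whereas Corollary \ref{siegel}(2) gives a Siegel cusp form of weight three over $\Q$. It does the same for $x^5-4x+2$. This polynomial has Galois group $S_5$ and three real roots, so complex conjugation acts as a transposition. That case is excluded by the sign conditions of \cite{TY} and \cite{Ya}.

\end{document}
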